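\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,enumerate}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{pro}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{hyp}[theo]{Hypothesis}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}

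\title[Exact decay of eigenfunctions on a strip]
{Exact decay rate of the eigenfunctions of random operators on a strip}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Anderson model, strip, Lyapunov exponent, localization length,
Markov chain, Laplace transform}
\subjclass[2020]{Primary: 82B44; Secondary: 37H15, 47B80, 60J05}

\begin{abstract}
We prove that, almost surely, every eigenfunction of the Anderson model on a
strip decays exactly at the rate of the smallest positive Lyapunov exponent.
This settles a conjecture stated by Goldsheid and Sodin, as well as its version
for random block Jacobi operators stated by Macera and Sodin. The limit holds
along each row of the strip. The law of the potential may be singular, Bernoulli
for instance, and only a logarithmic moment is assumed. Our probabilistic
estimates come from the Laplace transform of a non-negative additive functional
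of the projective Markov chain.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We determine the rate of decay of the eigenfunctions of a random Schr\"odinger
operator on a strip of width $W$. At each energy $E$, the transfer matrices of
such an operator have $W$ positive Lyapunov exponents
$\gamma_1(E)>\dots>\gamma_W(E)$. In physics the localization length is
identified with $1/\gamma_W(E)$, see \cite{MK,PS}. One half of this
identification is a theorem: almost surely, every eigenfunction decays \emph{at
least} at the rate $\gamma_W(E)$. See Lacroix \cite{Lac} for regular laws,
Carmona, Klein and Martinelli \cite{CKM} ($W=1$) and Klein, Lacroix and Speis
\cite{KLS} for singular laws, and Macera and Sodin \cite{MS} for block Jacobi
operators. The works \cite{CKM,KLS,MS} assume a moment of some positive order.
For $W=1$, Hurtado \cite{Hur} obtains localization under logarithmic moments of
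higher order.

The other half says that no eigenfunction decays faster. It is stated as a
conjecture by Goldsheid and Sodin \cite{GS} and, for block Jacobi operators, in
the remark following \cite[Theorem~1]{MS}. The bound of Craig and Simon
\cite{CS} shows that two consecutive values of an eigenfunction cannot decay
faster than at the rate $\gamma_1(E)$, which is the expected rate only if $W=1$.
For $W\ge2$ the best results we know of are those of \cite{GS}, which concern
sufficiently regular laws: the rate along any subsequence is strictly less than
$\gamma_1(E)$, and it equals $\gamma_W(E)$ along some subsequence. For a
Bernoulli potential we know of no improvement on the bound $\gamma_1(E)$.

Here we prove the conjecture for every width, with no regularity assumption, and
under the logarithmic moment which is used to define the exponents. There are
two difficulties. First, the Oseledets theorem concerns a fixed energy, and its
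conclusion does fail at some random energies \cite{GK}. Second, even where it
holds, there are solutions decaying at each of the rates
$\gamma_1,\dots,\gamma_W$. One must show that the eigenfunction avoids a certain
hyperplane, and a singular law offers no continuous parameter to average over.

Our starting point is an idea of Herv\'e and P\`ene \cite{HP}. When an additive
functional of a Markov chain is \emph{non-negative}, its Laplace operators are
bounded without any exponential moment, and ordinary moments suffice to control
their spectral radius as the parameter varies. The logarithm of the norm of a
solution is not such a functional. It becomes one after adding a sum of
independent variables which depends neither on the energy nor on the solution.
We obtain exponential bounds that can be summed over many energies, and the added
term is removed afterwards by one application of the law of large numbers. We
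then show that an eigenfunction which decays too fast would be determined too
accurately by the past of the chain.

Section~\ref{results} contains the statements, first for the operators and then
for general products of random matrices depending on a parameter. The strip is
reduced to the block Jacobi model in Section~\ref{sec-strip}, and that model is
treated in Section~\ref{sec-jacobi}. The general results are proved in
Appendix~\ref{app}, which ends with a counter-example on the moment condition.

\section{Notations and main results}\label{results}

\subsection{Exact decay, examples}
Let $W\ge1$. Let $(L_n)_{n\in\Z}$ and $(V_n)_{n\in\Z}$ be two independent
sequences of i.i.d.\ real $W\times W$ matrices, with $L_n$ invertible and $V_n$
symmetric. Let $\D$ be $\Z$ or $\N=\{1,2,\dots\}$. For $\psi:\D\to\C^W$ we set
\begin{equation}\label{def-H}
(H\psi)(n):=L_n\psi(n+1)+V_n\psi(n)+L_{n-1}^{\top}\psi(n-1),\qquad n\in\D,
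\end{equation}
with $\psi(0):=0$ if $\D=\N$. The equation $H\psi=E\psi$ reads
$\Psi_n=T_n(E)\Psi_{n-1}$, where
\[
\Psi_n:=\begin{pmatrix}\psi(n+1)\\ L_n^\top\psi(n)\end{pmatrix},\qquad
T_n(E):=\begin{pmatrix}L_n^{-1}(E-V_n)&-L_n^{-1}\\ L_n^\top&0\end{pmatrix}.
\]
These matrices are symplectic. For $m\le n$ we write
$T_{m,n}:=T_n\cdots T_{m+1}$.

\begin{defi}
For $E\in\R$, let $\cK(E)$ be the space of the solutions $\psi:\D\to\R^W$ of
$H\psi=E\psi$ which are {\bf tempered}, that is
$\limsup_{|n|\to\infty}|n|^{-1}\log|\psi(n)|\le0$.
\end{defi}

This space contains the real and imaginary parts of every eigenfunction with
eigenvalue $E$.

\begin{hyp}\label{hypH}\leavevmode
\begin{itemize}
\item[(M)] $\E\big[\log^+\|V_0\|+\log^+\|L_0\|+\log^+\|L_0^{-1}\|\big]<\infty$.
\item[(Z)] For every $E\in\R$, the support of the law of $T_0(E)$ generates a
Zariski dense subgroup of $\Sp(2W,\R)$.
\end{itemize}
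\end{hyp}

The Lyapunov exponents $\gamma_1(E),\dots,\gamma_{2W}(E)$ are defined by
$\Gamma_0:=0$ and
\[
\Gamma_k(E)=\gamma_1(E)+\dots+\gamma_k(E)
:=\lim_n\frac1n\,\E\log\|\wedge^kT_{0,n}(E)\|.
\]
By the theorems of Guivarc'h--Raugi and Goldsheid--Margulis (\cite{GR,GM}, see
also \cite[Theorem~10.9]{BQ}), Hypothesis~\ref{hypH} implies that, for every $E$,
\begin{equation}\label{simple}
\gamma_1(E)>\dots>\gamma_W(E)>0,\qquad \gamma_{2W+1-k}(E)=-\gamma_k(E).
\end{equation}
In particular $\Gamma_{W-1}=\Gamma_{W+1}=\Gamma_W-\gamma_W$.

\begin{theo}[Block Jacobi operators]\label{thm-jacobi}
Assume Hypothesis~\ref{hypH}, and fix $h\in\R^W\setminus\{0\}$. Almost surely,
for every $E\in\R$ the space $\cK(E)$ has dimension at most one, and every
non-zero $\psi\in\cK(E)$ satisfies
\begin{equation}\label{main}
\lim_{|n|\to\infty}\frac{\log|\psi(n)|}{|n|}
=\lim_{|n|\to\infty}\frac{\log|h\cdot\psi(n)|}{|n|}=-\gamma_W(E).
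\end{equation}
\end{theo}

The assumptions of \cite{MS} imply Hypothesis~\ref{hypH} (see
Section~\ref{sec-strip}), so the conjecture holds in the generality in which it
is stated there. The main example is the following.

\begin{theo}[Anderson model on a strip]\label{thm-strip}
Let $\mathcal G$ be a connected graph with $W$ vertices. Let $H$ be the sum of
the adjacency operator of $\D\times\mathcal G$ and of an i.i.d.\ real potential
$(v_{n,i})$. Assume that $v_{n,i}$ is not almost surely constant and that
$\E\log^+|v_{n,i}|<\infty$. Then, almost surely, for every eigenvalue $E$ of $H$,
every associated eigenfunction $\psi$ and every vertex $i$ of $\mathcal G$,
\[
\lim_{|n|\to\infty}\frac{\log|\psi(n,i)|}{|n|}=-\gamma_W(E).
\]
\end{theo}

\begin{rem}
These statements describe a complete set of eigenfunctions. Indeed $H$ is almost
surely essentially self-adjoint on finitely supported sequences, by Carleman's
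criterion, and its spectral measures are carried by the energies which admit a
non-zero polynomially bounded solution (see \cite{Ber}). By \eqref{main} these
energies are eigenvalues. The assertion on $\dim\cK(E)$ is a necessary part of
the problem, since two independent eigenfunctions would have a combination
decaying faster than $\gamma_W$. For the Anderson model with an absolutely
continuous law, simplicity of the eigenvalues is a theorem of Simon \cite{Sim}.
\end{rem}

\begin{rem}\label{rem-method}
Let us outline the proof. A tempered solution is exponentially small somewhere
in $[0,m]$. Its energy is then exponentially close to an eigenvalue of a finite
box, which is independent of the coefficients located after $m$. It follows that
the conclusion of the Oseledets theorem holds at $E$. This use of the eigenvalues
of a box is classical \cite{vDK,JZ}, and for $W=1$ and bounded potentials the same
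conclusion is reached in \cite{BDF}.

The main step comes next. Suppose that $\psi$ decays at the rate $\gamma_j$. Then
the coefficients up to $m$ determine $E$ and the direction of $\Psi_0$ up to an
error of about $e^{-\gamma_jm}$. Consider the $(W+1)$-plane spanned by $\Psi_0$
and by $W$ growing solutions. At time $m$ its volume falls short of the maximal
one by a factor $e^{-(\gamma_j-\gamma_W)m}$, which is much larger than this
error. So the position of the plane at time $m$ is known from the past. After
time $m$ it must therefore grow at the maximal rate, and this forces $j=W$.
\end{rem}

\subsection{Notations}
The spaces $\R^d$, $\C^d$ and their exterior powers carry their usual norms
$|\cdot|$. The product $x\cdot y$ is bilinear, and $\hat x:=x/|x|$. For a matrix
$B$ and a $k$-vector $\eta$ we write $B\eta$ for $(\wedge^kB)\eta$, and we set
$\|B\|_k:=\|\wedge^kB\|$, with $\|B\|_0=1$. For a real vector $x$, we denote by
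$\iota_x$ the adjoint of $\eta\mapsto x\wedge\eta$. Both maps have norm at most
$|x|$. A sequence $\eps_m\ge0$ is \emph{exponentially small} if
$\limsup m^{-1}\log\eps_m<0$. In almost sure statements, the terms $o(\cdot)$ and
$O(\cdot)$ may depend on the outcome, on the energy and on the solution.

Our general results are stated in the following setting. Let
$(\omega_n)_{n\in\Z}$ be i.i.d.\ with values in a standard Borel space, and let
$\cF_m:=\sigma(\omega_n,\,n\le m)$. Let $I$ be a compact interval, and let $\cV$
be a Euclidean space of dimension at least two, with unit sphere $\bS$. We are
given measurable maps $g(E,\omega)\in\GL(\cV)$, for $E\in I$, and $a(\omega)\ge1$.
We set
\[
G_{m,n}(E):=g(E,\omega_n)\cdots g(E,\omega_{m+1}),\qquad
A_{m,n}:=\sum_{k=m+1}^na(\omega_k),\qquad \bar a:=\E\,a(\omega_0),
\]
and $\lambda(E):=\lim_nn^{-1}\E\log\|G_{0,n}(E)\|$.

\subsection{General results}

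\begin{hyp}\label{hypG}\leavevmode
\begin{enumerate}[(a)]
\item We have $\bar a<\infty$ and, for all $E,E'\in I$ and all $\omega$,
\[
\|g(E,\omega)^{\pm1}\|\le e^{a(\omega)},\qquad
\|g(E,\omega)-g(E',\omega)\|\le e^{a(\omega)}|E-E'|.
\]
\item For every $E\in I$, the support of the law of $g(E,\omega_0)$ is strongly
irreducible: it preserves no finite union of non-zero proper subspaces.
\item For every $E\in I$, we have
$\lim_nn^{-1}\E\log\|G_{0,n}(E)\|_2<2\lambda(E)$.
\end{enumerate}
\end{hyp}

This hypothesis is in force in the rest of the section. For $v\in\bS$ we set
\[
\xi_E(\omega,v):=a(\omega)+\log|g(E,\omega)v|,\qquad
S_{m,n}(E,v):=A_{m,n}+\log|G_{m,n}(E)v|.
\]
Then $0\le\xi_E\le2a$, and $S_{0,n}(E,v)$ is the sum of the values of $\xi_E$
along the Markov chain $(\omega_k,\widehat{G_{0,k-1}v})$, $1\le k\le n$. For
$t\ge0$ the associated Laplace operator is
\[
(P_{t,E}\varphi)(v):=\E\Big[e^{-t\xi_E(\omega_1,v)}\,
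\varphi\big(\widehat{g(E,\omega_1)v}\big)\Big].
\]
It is a positive contraction of the space of continuous functions on $\bS$, and
\begin{equation}\label{laplace}
(P_{t,E}^n\mathbf 1)(v)=\E\big[e^{-tS_{0,n}(E,v)}\big].
\end{equation}

\begin{theo}\label{thm-laplace}
The function $\lambda$ is continuous on $I$. For every $\eps>0$ there exist
$t_0>0$ and $C>0$ such that
\[
\forall t\in(0,t_0],\ \forall E\in I,\ \forall n\ge0,\qquad
\|P_{t,E}^n\|\le C\,e^{-tn(\bar a+\lambda(E)-\eps)}.
\]
\end{theo}

Together with Jensen's inequality, this says that the spectral radius of
$P_{t,E}$ is $1-t(\bar a+\lambda(E))+o(t)$, uniformly in $E$. In \cite{HP} the
spectral radius of Laplace operators is differentiated by means of the
Keller--Liverani theorem \cite{KL}. We need its derivative at $t=0$ only, and
there a direct argument replaces that theorem. The continuity of $\lambda$ is
known \cite{FK}. Other one-sided deviation bounds without exponential moments are
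proved, by a different method, in \cite{Gou,Pen}.

The next result concerns all the parameters at once. Its first assertion is a
variant of the bound of \cite{CS}.

\begin{pro}\label{pro-all}\leavevmode
\begin{enumerate}[(i)]
\item Almost surely, for every $E\in I$ and every sequence $E_N\to E$ in $I$,
\begin{gather}
\max_{0\le m\le n\le N}\big(\log\|G_{m,n}(E_N)\|-(n-m)\lambda(E)\big)=o(N),
\label{upper}\\
\|G_{0,N}(E_N)-G_{0,N}(E)\|\le|E_N-E|\,e^{N\lambda(E)+o(N)}.\label{lip}
\end{gather}
Only Hypothesis~\ref{hypG}(a) is needed for this.
\item For every $\eps>0$ there is an integer $M$ such that, almost surely, for
all large $\ell$ and all $E\in I$,
\[
\max_{0\le j<M}\log\|G_{j\ell,(j+1)\ell}(E)\|\ge(\lambda(E)-\eps)\ell.
\]
\end{enumerate}
\end{pro}

Much more is true for the parameters which can be guessed from the past.

\begin{defi}
A {\bf forecast} is a sequence $(\cE_m)_{m\ge1}$, where $\cE_m$ is a list of
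$N_m$ random points of $I$ which are $\cF_m$-measurable, $N_m$ is deterministic,
and $\log N_m=o(m)$. For a given outcome, a point $E\in I$ is {\bf predicted} if
$\dist(E,\cE_m)$ is exponentially small.
\end{defi}

\begin{theo}\label{thm-pred}
Fix a forecast, a vector $f\in\bS$ and a sequence of $\cF_m$-measurable vectors
$v_m\in\bS$. Almost surely, every predicted $E$ has the following properties.
\begin{enumerate}[(i)]
\item Let $(w_m)$ be any sequence in $\bS$ such that $\min_\pm|w_m\pm v_m|$ is
exponentially small. For every small enough $\theta>0$ we have, uniformly for
$m\le n\le(1+\theta)m$,
\[
\log|G_{m,n}(E)w_m|\ge(n-m)\lambda(E)-o(m).
\]
\item We have $n^{-1}\log\|G_{0,n}(E)\|\to\lambda(E)$.
\item Every $v\in\cV$ such that $n^{-1}\log|G_{0,n}(E)v|\to\lambda(E)$ also
satisfies $n^{-1}\log|f\cdot G_{0,n}(E)v|\to\lambda(E)$.
\end{enumerate}
\end{theo}

These three results are proved in Appendix~\ref{app}.

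\section{Anderson model on a strip: proof of Theorem \ref{thm-strip}}
\label{sec-strip}

Let $\Sigma_L$ and $\Sigma_V$ be the supports of the laws of $L_0$ and $V_0$. By
a theorem of Goldsheid \cite{G95}, in the form given in \cite[Section~3.2]{MS},
Condition (Z) holds under the two following assumptions:
\begin{itemize}
\item the Zariski closure of the group generated by $\Sigma_L\Sigma_L^{-1}$ meets
$\Sigma_L$;
\item the elements of $\Sigma_V$ have no common invariant subspace other than
$\{0\}$ and $\R^W$, and $\Sigma_V-\Sigma_V$ contains a matrix of rank one.
\end{itemize}
These are the assumptions (B) and (C) of \cite{MS}. The remaining assumption of
\cite{MS} is a moment of positive order for $\|V_0\|$ and $\|L_0^{\pm1}\|$, which
implies (M).

On the strip, $L_n$ is the identity, and $V_n$ is the sum of the adjacency matrix
of $\mathcal G$ and of $\diag(v_{n,i})_i$. Thus (M) and the first assumption hold.
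The set $\Sigma_V-\Sigma_V$ contains a non-zero multiple of each coordinate
projection. A common invariant subspace is therefore spanned by coordinate
vectors, and it is trivial because $\mathcal G$ is connected. So (Z) holds.
Theorem~\ref{thm-strip} follows from Theorem~\ref{thm-jacobi}, applied with each
coordinate vector $h$. \qed

\section{Block Jacobi operators: proof of Theorem \ref{thm-jacobi}}
\label{sec-jacobi}

We assume Hypothesis~\ref{hypH} and set $\omega_n:=(L_n,V_n)$. It suffices to
treat the energies of a fixed compact interval $I$. The general results will be
applied countably many times, and we discard the corresponding null sets. By (M)
we may also assume that $\log^+\|L_n^{\pm1}\|+\log^+\|V_n\|=o(|n|)$. We often omit
the argument $E$ in $T_{m,n}$, $\Gamma_k$ and $\gamma_k$.

\subsection{Transfer matrices}
The symplectic form is $[(x,y),(x',y')]:=x\cdot y'-y\cdot x'$. We associate $U_n$
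with a solution $u$, and $\Phi_n$ with a solution $\phi$, as we associated
$\Psi_n$ with $\psi$. If $H\psi=E\psi$ and $Hu=zu$, with $E,z\in\C$, then
\eqref{def-H} gives Green's formula
\begin{equation}\label{green}
[\Psi_q,U_q]-[\Psi_p,U_p]=(E-z)\sum_{p<n\le q}\psi(n)\cdot u(n).
\end{equation}
We have $[x,y]=x\cdot Jy$ for a real orthogonal matrix $J$. If $X$ is a real or
complex Lagrangian subspace, its orthogonal complement is $\overline{JX}$. Hence
\begin{equation}\label{dist}
\dist(x,X)=\max\big\{|[x,y]|\,:\,y\in X,\ |y|=1\big\}.
\end{equation}

For $1\le k\le2W-1$, let $\cV_k\subset\wedge^k\R^{2W}$ be the span of the
$k$-vectors representing isotropic subspaces if $k\le W$, and coisotropic
subspaces if $k\ge W$. Note that $\mathbf y\wedge x\in\cV_{W+1}$ whenever $W\ge2$,
$x\in\R^{2W}$ and $\mathbf y$ represents a Lagrangian subspace.

\begin{lem}\label{lem-hyp}
The restriction $g$ of $\wedge^kT_0$ to $\cV_k$ satisfies Hypothesis~\ref{hypG},
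with $\|G_{m,n}\|=\|T_{m,n}\|_k$ and $\lambda=\Gamma_k$.
\end{lem}

\begin{proof}
The space $\cV_k$ is spanned by the orbit of a highest weight vector, so it is an
irreducible representation of $\Sp(2W,\R)$. This group is Zariski connected, and
so (Z) gives (b). By the Cartan decomposition, the norm of $\wedge^kB$ is attained
on $\cV_k$ when $B$ is symplectic. The product of the two largest singular values
of $\wedge^kB$ is $\|B\|_{k-1}\|B\|_{k+1}$, and
$\Gamma_{k-1}+\Gamma_{k+1}<2\Gamma_k$ by \eqref{simple}. This gives (c). Finally
set $\tau:=(\|L_0\|+\|L_0^{-1}\|)(2+\max_I|E|+\|V_0\|)$. It bounds
$\|T_0(E)^{\pm1}\|$ and the Lipschitz constant of $T_0$ on $I$. So (a) holds with
$a:=2W\log(2\tau)$.
\end{proof}

In particular $\gamma_W$ is continuous, and $\min_I\gamma_W>0$.

When $\D=\Z$, the reflection $n\mapsto-n$ changes $H$ into the operator with
coefficients $(L_{-n-1}^\top,V_{-n})$. Let us check that this operator satisfies
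Hypothesis~\ref{hypH} with the same exponents. We have $T_n=N(L_n)R(V_n)$, where
\[
N(L):=\begin{pmatrix}L^{-1}&0\\0&L^\top\end{pmatrix},\qquad
R(V):=\begin{pmatrix}E-V&-1\\1&0\end{pmatrix}.
\]
If $\varsigma$ exchanges the two halves of $\R^{2W}$, then
$N(L^\top)R(V)=\varsigma\,(R(V)N(L))^{-1}\varsigma$. Since
$R_0(NR)R_0^{-1}=(R_0N)(RN)(R_0N)^{-1}$, the group generated by the matrices $RN$
contains a conjugate of the group generated by the matrices $NR$. So (Z) is
preserved. The exponents are preserved as well, because
$\|B^{-1}\|_k=\|B\|_k$ for symplectic $B$, and a product of matrices $RN$ is a
product of matrices $NR$ up to one factor at each end. Thus every result proved
at $+\infty$ has a counterpart at $-\infty$, and it is enough to prove
\eqref{main} for $n\to+\infty$.

\subsection{The Oseledets theorem at the eigenvalues}

\begin{lem}\label{lem-dicho}
For all invertible real matrices $B,B'$ of size $2W$ and all $x\in\R^{2W}$,
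\[
|x|\,\|B'B\|_W\le|B'x|\,\|B'\|_{W-1}\|B\|_W+|B^{-1}x|\,\|B'\|_W\|B\|_{W+1}.
\]
\end{lem}

\begin{proof}
We may assume that $|x|=1$. Let $\eta_0$ be a unit $W$-vector and
$\eta:=B\eta_0$. Apply $B'$ to the identity
$\eta=x\wedge\iota_x\eta+\iota_x(x\wedge\eta)$, and use
$x\wedge\eta=B(B^{-1}x\wedge\eta_0)$.
\end{proof}

For an interval $[p,q]\subset\D\cap[-m,m]$, let $H_{[p,q]}$ be the finite
symmetric matrix obtained by restricting $H$. Let $\cE_m$ list the eigenvalues of
all these matrices, each one being replaced by the nearest point of $I$. This list
is $\cF_m$-measurable and has at most $W(2m+1)^3$ entries. It is the only forecast
that we use.

\begin{pro}\label{pro-predicted}
Almost surely, every $E\in I$ such that $\cK(E)\ne\{0\}$ is predicted.
\end{pro}

\begin{proof}
Let $M$ be given by Proposition~\ref{pro-all}(ii) on $\cV_W$, with
$\eps:=\frac14\min_I\gamma_W$. Let $\psi\in\cK(E)$ be non-zero, and set
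$\ell:=\lfloor m/(2M)\rfloor$. For large $m$ there is $q=(2j+1)\ell$, with
$0\le j<M$, such that
$\|T_{q-\ell,q+\ell}\|_W\ge e^{2\ell(\Gamma_W-\eps)}$. We apply
Lemma~\ref{lem-dicho} with $B=T_{q-\ell,q}$, $B'=T_{q,q+\ell}$ and $x=\Psi_q$, and
we bound the norms on the right by \eqref{upper}. Since $\psi$ is tempered, we get
\[
|\Psi_q|\le\big(|\Psi_{q+\ell}|+|\Psi_{q-\ell}|\big)\,
e^{(2\eps-\gamma_W)\ell+o(\ell)}\le e^{-2\eps\ell+o(\ell)}.
\]
Thus $q\in[\ell,m]$ and $|\psi(q+1)|$ is exponentially small in $m$. If $\D=\Z$,
the reflection gives $p\in[-m,-\ell]$ such that $|\psi(p-1)|$ is exponentially
small. If $\D=\N$, we take $p=1$. The norm of $\psi_{|[p,q]}$ is bounded below as
$m\to\infty$, and
\[
\big\|(H_{[p,q]}-E)\psi_{|[p,q]}\big\|
\le|L_{p-1}^\top\psi(p-1)|+|L_q\psi(q+1)|.
\]
So the distance from $E$ to the spectrum of $H_{[p,q]}$ is exponentially small.
\end{proof}

We use the deterministic form of the Oseledets theorem
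\cite[Proposition~1.3]{Rue}. Let $(B_n)$ be real $d\times d$ matrices with
$\log^+\|B_n\|=o(n)$. Assume that
$n^{-1}\log\|B_n\cdots B_1\|_k\to\beta_1+\dots+\beta_k$ for $1\le k\le d$, where
$\beta_1>\dots>\beta_d$. Then there is a complete flag
$\R^d=F_1\supset\dots\supset F_{d+1}=\{0\}$ such that
$n^{-1}\log|B_n\cdots B_1x|\to\beta_k$ for all $x\in F_k\setminus F_{k+1}$.

Let $E\in I$ be such that $\cK(E)\ne\{0\}$. By Proposition~\ref{pro-predicted},
Lemma~\ref{lem-hyp} and Theorem~\ref{thm-pred}(ii), this result applies to
$(T_n(E))_{n\ge1}$ with $\beta_k=\gamma_k(E)$. Set $\cS^+:=F_{W+1}$. The solutions
with $U_0\in\cS^+$ decay exponentially at $+\infty$, and all the others grow
exponentially. The space $\cS^+$ has dimension $W$, and it is Lagrangian by
\eqref{green}. If $\D=\Z$, let $\cS^-$ be the analogous Lagrangian space at
$-\infty$. If $\D=\N$, let $\cS^-:=\R^W\times\{0\}$. In both cases
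$\psi\mapsto\Psi_0$ identifies $\cK(E)$ with $\cS^+\cap\cS^-$. Every non-zero
$\psi\in\cK(E)$ is square summable and has a rate
\begin{equation}\label{rate}
\gamma(\psi):=-\lim_{n\to+\infty}\frac1n\log|\Psi_n|
\in\{\gamma_1(E),\dots,\gamma_W(E)\}.
\end{equation}

\subsection{Guessing an eigenfunction from the past}\label{sec-guess}
Fix a countable set of finitely supported unit vectors which is dense in the unit
sphere of $\ell^2(\D;\R^W)$. Let $\chi$ belong to this set, and let $\rho>0$ be
rational. For $m\ge1$, let $\cP_m$ be the set of the pairs
$(E',x)\in I\times\R^{2W}$, with $x\in\R^W\times\{0\}$ if $\D=\N$, such that the
solution of $H\phi=E'\phi$ with $\Phi_0=x$ satisfies
\begin{equation}\label{def-P}
\sum_{n\in\D,\ n\le m}|\phi(n)-\chi(n)|^2\le\frac1{16}
\qquad\text{and}\qquad|\Phi_m|\le e^{-\rho m}.
\end{equation}
These conditions are Borel in $((\omega_n)_{n\le m},E',x)$, and $\cP_m$ is
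compact. A Borel set with compact sections has a Borel projection and a Borel
selection \cite[Theorem~18.18]{Kec}. So there is an $\cF_m$-measurable pair
$(E_m,x_m)\in I\times\R^{2W}$ which belongs to $\cP_m$ whenever
$\cP_m\neq\emptyset$. We fix one such sequence for each of the countably many
pairs $(\chi,\rho)$.

We say that $(\chi,\rho)$ \emph{fits} a normalized $\psi\in\cK(E)$ if
$\|\psi-\chi\|\le1/4$ and $\rho<\gamma(\psi)$.

\begin{lem}\label{lem-guess}
If $(\chi,\rho)$ fits $\psi\in\cK(E)$, then $\liminf_m|x_m|>0$ and, for large $m$,
\[
|E_m-E|\le3e^{-2\rho m},\qquad\dist(x_m,\cS^+\cap\cS^-)=O(e^{-\rho m}).
\]
\end{lem}

\begin{proof}
For large $m$, the support of $\chi$ lies in $(-\infty,m]$ and
$(E,\Psi_0)\in\cP_m$. Hence the solution $\phi$ defined by $(E_m,x_m)$ satisfies
\eqref{def-P}. If $x_m\to0$ along a subsequence, then $\phi\to0$ on the support of
$\chi$, which contradicts \eqref{def-P}.

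We shall apply \eqref{green} to $\phi$ and to solutions with initial value in
$\cS^-$. The boundary term at the left end of $\D$ then vanishes. On $\N$ this is
the boundary condition. On $\Z$ it holds because $\phi$ is bounded near $-\infty$,
while the other solution decays exponentially. Since
$\sum_{n\le m}\psi(n)\cdot\phi(n)\ge1-\frac14-\frac14-\frac1{16}>\frac13$, we obtain
\[
|E_m-E|\le3\,|[\Psi_m,\Phi_m]|\le3e^{-2\rho m}.
\]
Now let $u$ be a solution at the energy $E$ with $|U_0|=1$. If $U_0\in\cS^+$, then
\[
|[x_m,U_0]|\le|\Phi_m|\,|U_m|+|E_m-E|\sum_{n=1}^m|\phi(n)|\,|u(n)|=O(e^{-\rho m}).
\]
If $U_0\in\cS^-$, summing over $n\le0$ gives $|[x_m,U_0]|=O(|E_m-E|)$. These bounds
are uniform in $U_0$, because $\cS^\pm$ have finite dimension. By \eqref{dist},
$\dist(x_m,\cS^\pm)=O(e^{-\rho m})$. To conclude, observe that
$\dist(\cdot,\cS^+)+\dist(\cdot,\cS^-)$ and $\dist(\cdot,\cS^+\cap\cS^-)$ are two
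norms on $\R^{2W}/(\cS^+\cap\cS^-)$, and that they do not depend on $m$.
\end{proof}

\subsection{Dimension of $\cK(E)$}

\begin{lem}\label{lem-transv}
For each $m$, let $\mathbf x_m$ be an $\cF_m$-measurable unit $W$-vector which
represents a Lagrangian subspace $X_m$ of $\C^{2W}$. Almost surely, for every
$E\in I$ and every non-zero $\psi\in\cK(E)$,
\[
\dist(\Psi_m,X_m)\ge e^{-o(m)}|\Psi_m|.
\]
\end{lem}

\begin{proof}
The group $\Sp(2W,\C)$ preserves $\cV_W\otimes\C$ and acts transitively on the
Lagrangian subspaces. So the real and imaginary parts of $\mathbf x_m$ belong to
$\cV_W$. One of them has norm at least $1/2$, and we let $v_m$ be its direction.
Set $n:=\lfloor(1+\theta)m\rfloor$. Since $T_{m,n}$ is real,
Theorem~\ref{thm-pred}(i) gives, for small $\theta$,
\begin{equation}\label{vol}
|T_{m,n}\mathbf x_m|\ge e^{(n-m)\Gamma_W-o(m)}.
\end{equation}
Suppose that the conclusion fails. Then there is $\kappa>0$ such that, for
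infinitely many $m$, some unit vector $x\in X_m$ satisfies
$|x-\hat\Psi_m|\le e^{-\kappa m}$. Take $\theta<\kappa/\gamma_1$. For these $m$,
when they are large, \eqref{rate} and \eqref{upper} give
\[
|T_{m,n}x|\le|\Psi_n|/|\Psi_m|+e^{-\kappa m}\|T_{m,n}\|\le1 .
\]
Now $\mathbf x_m=x\wedge\eta$ with $|\eta|=1$. Hence
$|T_{m,n}\mathbf x_m|\le\|T_{m,n}\|_{W-1}\le e^{(n-m)\Gamma_{W-1}+o(m)}$, which
contradicts \eqref{vol}.
\end{proof}

\begin{pro}\label{pro-simple}
Almost surely, $\dim\cK(E)\le1$ for every $E\in I$.
\end{pro}

\begin{proof}
For each pair $(\chi,\rho)$ we set
\[
\delta_m:=e^{-2\rho m},\qquad z_m:=E_m+i\delta_m,\qquad
X_m:=T_{p,m}(z_m)\big(\C^W\times\{0\}\big),
\]
where $p:=-m^2$ if $\D=\Z$, and $p:=0$ if $\D=\N$. Lemma~\ref{lem-transv} applies
to each of these sequences $(X_m)$.

Let $\psi,\psi'\in\cK(E)$ be normalized, and let $(\chi,\rho)$ fit $\psi$. By
Lemma~\ref{lem-guess}, $|E-z_m|\le4\delta_m$ for large $m$. A unit vector of $X_m$
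is of the form $U_m$, where $Hu=z_mu$ and $u(p)=0$. Formula \eqref{green}, applied
to $\bar u$ and $u$, gives
\[
2\delta_m\sum_{p<n\le m}|u(n)|^2=\big|[\bar U_m,U_m]\big|\le1 .
\]
In particular $|U_p|=|u(p+1)|\le\delta_m^{-1/2}$. The quantity $[\Psi'_p,U_p]$
vanishes if $\D=\N$. If $\D=\Z$, its modulus is at most $\delta_m^{1/2}$ for large
$m$, because $\psi'$ decays exponentially and $p=-m^2$. So \eqref{green}, applied
to $\psi'$ and $u$, gives $|[\Psi'_m,U_m]|\le5\delta_m^{1/2}$. By \eqref{dist},
\[
\dist(\Psi'_m,X_m)\le5e^{-\rho m}.
\]
Lemma~\ref{lem-transv} now shows that $\gamma(\psi')\ge\rho$. As $\rho$ can be
arbitrarily close to $\gamma(\psi)$, all the non-zero elements of $\cK(E)$ have
the same rate. Their initial values therefore lie in a single set
$F_k\setminus F_{k+1}$. Since $F_{k+1}$ is a hyperplane of $F_k$, this implies
that $\dim\cK(E)\le1$.
\end{proof}

If $W=1$, Theorem~\ref{thm-jacobi} follows from Proposition~\ref{pro-simple}, from
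\eqref{rate} and from Lemma~\ref{lem-transv} with $X_m=\{0\}\times\C$. From now on
we assume that $W\ge2$.

\subsection{Identification of the rate}
Fix a countable dense set of real Lagrangian subspaces. For each $Y$ in this set,
represented by a $W$-vector $\mathbf y$, and for each pair $(\chi,\rho)$, define
\[
\zeta'_m:=T_{0,m}(E_m)(\mathbf y\wedge x_m)\in\cV_{W+1}.
\]
This vector is $\cF_m$-measurable. We shall use Theorem~\ref{thm-pred} for the
countably many sequences of directions obtained in this way, the direction of the
zero vector being fixed arbitrarily.

Let $\psi\in\cK(E)$ be normalized, with $\gamma(\psi)=\gamma_j$. Choose $Y$ such
that $Y\cap\cS^+=\{0\}$, which is a non-empty open condition. Choose a pair
$(\chi,\rho)$ which fits $\psi$ and satisfies
\begin{equation}\label{rho}
\gamma_j-\gamma_W<\rho<\gamma_j .
\end{equation}
We compare $\zeta'_m$ with $\zeta_m:=T_{0,m}(E)(\mathbf y\wedge\Psi_0)$.

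\begin{lem}\label{lem-zeta}
We have $m^{-1}\log|\zeta_m|\to\Gamma_W-\gamma_j$, and
$\min_\pm|\hat\zeta_m\pm\hat\zeta'_m|$ is exponentially small.
\end{lem}

\begin{proof}
The upper bound in the first assertion follows from
$|\zeta_m|\le|T_{0,m}\mathbf y|\,|\Psi_m|$. For the lower bound, choose
$s_1,\dots,s_W\in\cS^+$ such that $s_j=\Psi_0$ and
$m^{-1}\log|T_{0,m}s_i|\to-\gamma_i$. These vectors have distinct exponents, so
they form a basis of $\cS^+$. Since $\det T_{0,m}=1$, we have
\[
0<|\mathbf y\wedge s_1\wedge\dots\wedge s_W|
\le|\zeta_m|\prod_{i\ne j}|T_{0,m}s_i|
=|\zeta_m|\,e^{-(\Gamma_W-\gamma_j)m+o(m)}.
\]

By Proposition~\ref{pro-simple}, $\cS^+\cap\cS^-=\R\Psi_0$. So
Lemma~\ref{lem-guess} gives $x_m=c_m\Psi_0+O(e^{-\rho m})$, with $|c_m|$ bounded
below for large $m$. Using \eqref{upper} and \eqref{lip} on $\cV_{W+1}$, we obtain
\[
|c_m^{-1}\zeta'_m-\zeta_m|\le e^{(\Gamma_{W+1}-\rho)m+o(m)}
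=|\zeta_m|\,e^{(\gamma_j-\gamma_W-\rho)m+o(m)} .
\]
The second assertion follows from \eqref{rho}.
\end{proof}

We can therefore apply Theorem~\ref{thm-pred}(i) on $\cV_{W+1}$, with
$v_m=\hat\zeta'_m$ and $w_m=\hat\zeta_m$. For small $\theta$ and
$n=\lfloor(1+\theta)m\rfloor$, it gives
\[
\log|\zeta_n|-\log|\zeta_m|\ge(n-m)(\Gamma_W-\gamma_W)-o(m).
\]
By Lemma~\ref{lem-zeta}, the left side is $(n-m)(\Gamma_W-\gamma_j)+o(m)$. Hence
$\gamma_j\le\gamma_W$, that is
\begin{equation}\label{slowest}
\gamma(\psi)=\gamma_W(E).
\end{equation}

\subsection{Decay of a single coordinate}
We keep the same notations. We may assume that $|h|=1$. Set
$\mathbf h:=(h,0)\in\R^{2W}$, so that $\mathbf h\cdot\Psi_m=h\cdot\psi(m+1)$. Since
$|h\cdot\psi(m+1)|\le|\psi(m+1)|\le|\Psi_m|$, Theorem~\ref{thm-jacobi} will follow
from \eqref{slowest} and from
\begin{equation}\label{coord}
|\mathbf h\cdot\hat\Psi_m|\ge e^{-o(m)}.
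\end{equation}

Let $\pi$ be the orthogonal projection of $\wedge^W\R^{2W}$ onto $\cV_W$. It
commutes with the symplectic group, because this group is stable under
transposition. The linear map $\Lambda:=\pi\circ\iota_{\mathbf h}$ from
$\cV_{W+1}$ to $\cV_W$ is not zero. Indeed
$\Lambda(\mathbf h\wedge\mathbf d)=\mathbf d$ if $\mathbf d$ represents
$\{0\}\times\R^W$. By Lemma~\ref{lem-zeta} and \eqref{slowest}, $\zeta_m$ grows at
the rate $\Gamma_{W+1}$. So Theorem~\ref{thm-pred}(iii) on $\cV_{W+1}$, with a
fixed unit vector $f$ in the range of $\Lambda^\top$, gives
$|\Lambda\hat\zeta_m|\ge e^{-o(m)}$.

Together with Lemma~\ref{lem-zeta}, this shows that the directions of
$\Lambda\zeta_m$ and of $\Lambda\zeta'_m$ are exponentially close, up to sign. The
second one is $\cF_m$-measurable. By Theorem~\ref{thm-pred}(i) on $\cV_W$, for
small $\theta$ and $n=\lfloor(1+\theta)m\rfloor$,
\[
|T_{m,n}\,\iota_{\mathbf h}\hat\zeta_m|\ge|T_{m,n}\Lambda\hat\zeta_m|
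\ge e^{(n-m)\Gamma_W-o(m)}.
\]
On the other hand $\hat\zeta_m=\hat\Psi_m\wedge\eta$ for a unit $W$-vector $\eta$,
so that
\[
\iota_{\mathbf h}\hat\zeta_m
=(\mathbf h\cdot\hat\Psi_m)\,\eta-\hat\Psi_m\wedge\iota_{\mathbf h}\eta.
\]
Since $|T_{m,n}\hat\Psi_m|\le1$ for large $m$, \eqref{upper} gives
\[
|T_{m,n}\,\iota_{\mathbf h}\hat\zeta_m|
\le|\mathbf h\cdot\hat\Psi_m|\,e^{(n-m)\Gamma_W+o(m)}+e^{(n-m)\Gamma_{W-1}+o(m)}.
\]
As $\Gamma_{W-1}<\Gamma_W$, the two bounds imply \eqref{coord}. The proof of
Theorem~\ref{thm-jacobi} is complete. \qed

\appendix
\section{Laplace operators and random parameters}\label{app}

We set $\mu(E):=\bar a+\lambda(E)$, which belongs to $[0,2\bar a]$.

\subsection{Proof of Theorem \ref{thm-laplace}}
We use Furstenberg's law of large numbers in the following form
\cite[Part~A, Corollary~III.3.4]{BL}: under Hypothesis~\ref{hypG}(a)--(b), for each
fixed $E$, we have $n^{-1}\E\log|G_{0,n}(E)v|\to\lambda(E)$ uniformly in $v\in\bS$.

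Fix $E_0\in I$ and $\eps>0$. Choose $\ell$ such that
$\inf_v\E S_{0,\ell}(E_0,v)>\ell(\mu(E_0)-\eps/2)$. Define
\[
\Theta(t,E,v):=\E\Big[\frac{1-e^{-tS_{0,\ell}(E,v)}}t\Big]\quad(t>0),\qquad
\Theta(0,E,v):=\E S_{0,\ell}(E,v).
\]
Because the functional is non-negative, the integrand lies between $0$ and the
integrable variable $2A_{0,\ell}$. By dominated convergence, $\Theta$ is
continuous on the compact set $[0,1]\times I\times\bS$. So there are $t_0\in(0,1]$
and a neighborhood $I_0$ of $E_0$ such that $\Theta\ge\ell(\mu(E_0)-\eps/2)$ on
$[0,t_0]\times I_0\times\bS$. For $t\le t_0$ and $E\in I_0$, \eqref{laplace} gives
\[
\|P_{t,E}^\ell\|=\sup_v\big(1-t\,\Theta(t,E,v)\big)\le e^{-t\ell(\mu(E_0)-\eps/2)}.
\]
Since $\|P_{t,E}\|\le1$, it follows that
\[
\forall n\ge0,\qquad\|P_{t,E}^n\|\le e^{2\bar a\ell}\,e^{-tn(\mu(E_0)-\eps/2)}.
\]
By Jensen's inequality, the left side is at least $e^{-t\,\E S_{0,n}(E,v)}$. Letting
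$n\to\infty$, we get $\mu\ge\mu(E_0)-\eps/2$ on $I_0$. Thus $\lambda$ is lower
semicontinuous. It is also upper semicontinuous, being the infimum of the
continuous functions $n^{-1}\E\log\|G_{0,n}(\cdot)\|$. We shrink $I_0$ so that
$\mu\le\mu(E_0)+\eps/2$ on $I_0$, and we cover $I$ by finitely many such
neighborhoods. \qed

\medskip
We record three estimates. First, Markov's inequality and
Theorem~\ref{thm-laplace}, applied with $\eps/2$, show that for every $\eps>0$
there are $C,c>0$ such that
\begin{equation}\label{tail}
\P\big(S_{0,n}(E,v)\le n\mu(E)-\eps m\big)\le Ce^{-cm}
\qquad(0\le n\le m,\ E\in I,\ v\in\bS).
\end{equation}
Second, by the strong law of large numbers, almost surely
\begin{equation}\label{lln}
\max_{0\le m\le n\le N}|A_{m,n}-(n-m)\bar a|=o(N),
\qquad\max_{1\le k\le N}a(\omega_k)=o(N).
\end{equation}
Third, let $E,E'\in I$ and $v,v'\in\bS$, and set $\delta:=|E-E'|+|v-v'|$. By
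Hypothesis~\ref{hypG}(a) we have $|G_{m,n}(E')v'|\ge e^{-A_{m,n}}$ and
$|G_{m,n}(E)v-G_{m,n}(E')v'|\le(n-m+1)e^{A_{m,n}}\delta$. Hence
\begin{equation}\label{pert}
(n-m+1)\,e^{2A_{m,n}}\,\delta\le\tfrac12\quad\Longrightarrow\quad
|G_{m,n}(E)v|\ge\tfrac12|G_{m,n}(E')v'|.
\end{equation}

\subsection{Proof of Proposition \ref{pro-all}}
(i) Let $\ell\ge1$, and let $I'$ be an open interval with rational ends which
meets $I$. The variables
$Y_j:=\sup_{E'\in I'\cap I}\log\|G_{j\ell,(j+1)\ell}(E')\|$ are i.i.d.\ and
integrable. Almost surely, the strong law holds for all these sequences at once.
Given $E$ and $\eps>0$, dominated convergence lets us choose $\ell$, and then
$I'\ni E$, such that $\E Y_0\le\ell(\lambda(E)+\eps)$. For large $N$ we have
$E_N\in I'$. Split $G_{m,n}(E_N)$ into complete blocks and at most $2\ell$ other
factors. Uniformly for $0\le m\le n\le N$, the blocks contribute at most
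$(n-m)(\lambda(E)+\eps)+o(N)$ to the logarithm of the norm. The other factors
contribute $o(N)$, by \eqref{lln}. This proves \eqref{upper}. Then \eqref{lip}
follows from \eqref{upper}, from \eqref{lln} and from the identity
\[
G_{0,N}(E_N)-G_{0,N}(E)=\sum_{k=1}^NG_{k,N}(E_N)
\big(g(E_N,\omega_k)-g(E,\omega_k)\big)G_{0,k-1}(E).
\]

(ii) Fix $v\in\bS$, and take a grid of $I$ with mesh $e^{-3\bar a\ell}$ and
$O(e^{3\bar a\ell})$ points. For a point $E'$ of the grid, the events
\[
S_{j\ell,(j+1)\ell}(E',v)\le\ell\,(\mu(E')-\eps/2),\qquad0\le j<M,
\]
are independent. By \eqref{tail}, each has probability at most $Ce^{-c\ell}$.
Choose $M>3\bar a/c$. By the Borel--Cantelli lemma, almost surely, for all large
$\ell$ there is no point of the grid at which all $M$ events occur. By \eqref{lln},
each $E'$ in the grid then has an index $j<M$ such that
$\log|G_{j\ell,(j+1)\ell}(E')v|\ge\ell(\lambda(E')-\eps/2)-o(\ell)$, where the last
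term does not depend on $E'$. We pass from the grid to $I$ by \eqref{pert} and by
the uniform continuity of $\lambda$. \qed

\subsection{Proof of Theorem \ref{thm-pred}}
(i) The list $\cE_m$ and the vector $v_m$ are independent of $(\omega_k)_{k>m}$.
By \eqref{tail}, the probability that
$S_{m,n}(E',v_m)\le(n-m)\mu(E')-\eps m$ for some $E'\in\cE_m$ and some
$n\in[m,2m]$ is at most $C(m+1)N_me^{-cm}$. This is summable for every $\eps>0$.
By the Borel--Cantelli lemma and \eqref{lln}, almost surely
\[
\log|G_{m,n}(E')v_m|\ge(n-m)\lambda(E')-o(m),
\]
uniformly for $E'\in\cE_m$ and $m\le n\le2m$.

Now let $E$ and $(w_m)$ be as in the statement. After changing signs, there is
$\kappa>0$ such that $\dist(E,\cE_m)+|w_m-v_m|\le e^{-\kappa m}$ for large $m$. If
$\theta\le\min(1,\kappa/(3\bar a))$, then by \eqref{lln} the condition in
\eqref{pert} holds for large $m$ and $m\le n\le(1+\theta)m$. Since $\lambda$ is
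continuous, (i) follows.

\smallskip
We make an observation which is used for both (ii) and (iii), omitting the
argument $E$. By (i) with $w_m=v_m$ and by \eqref{upper}, for small $\theta$ we have
\begin{equation}\label{window}
\log\|G_{m,n}\|=(n-m)\lambda+o(m),\qquad m\le n\le(1+\theta)m.
\end{equation}
The singular value decomposition gives
\begin{equation}\label{svd}
G_{m,n}/\|G_{m,n}\|=xy^\top+R,\qquad\|R\|=\|G_{m,n}\|_2/\|G_{m,n}\|^2,
\end{equation}
where $x,y\in\bS$ and the range of $R$ is orthogonal to $x$. The map $\wedge^2g$
satisfies Hypothesis~\ref{hypG}(a) with $2a+1$ in place of $a$, so \eqref{upper}
applies to it. By \eqref{window} and Hypothesis~\ref{hypG}(c), $\|R\|$ is
exponentially small in $m$, provided that $m\le n\le(1+\theta)m$ and that $n/m$
stays away from $1$.

\smallskip
(ii) The argument is the avalanche principle of Goldstein and Schlag \cite{GoS},
with blocks of geometrically growing lengths. Choose $b>1$ with $b^2<1+\theta$. Set
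$n_k:=\lfloor b^k\rfloor$ and $B_k:=G_{n_k,n_{k+1}}$, and write
$B_k/\|B_k\|=x_ky_k^\top+R_k$ as in \eqref{svd}. By \eqref{window},
\[
\alpha_k:=|y_{k+1}\cdot x_k|
\ge\frac{\|B_{k+1}B_k\|}{\|B_{k+1}\|\,\|B_k\|}-\|R_k\|-\|R_{k+1}\|
\ge e^{-o(n_k)}.
\]
So there is $k_0$ such that $\|R_k\|\le\alpha_{k-1}\alpha_k/8$ for $k\ge k_0$.
Define $u_{k_0}:=y_{k_0}$ and $u_{k+1}:=\widehat{B_ku_k}$, and let
$p_k:=|y_k\cdot u_k|$. We claim that $p_k\ge\alpha_{k-1}/2$ for $k\ge k_0$. This is
true for $k=k_0$. If it is true for $k$, then $\|R_k\|\le p_k\alpha_k/4$, and so
\[
p_k\le\frac{|B_ku_k|}{\|B_k\|}\le\frac54\,p_k,\qquad
\frac{|y_{k+1}\cdot B_ku_k|}{\|B_k\|}\ge\frac34\,p_k\alpha_k.
\]
Thus $p_{k+1}\ge3\alpha_k/5$, which proves the claim. Consequently
\[
\log\|G_{n_{k_0},n_k}\|\ge\sum_{i=k_0}^{k-1}
\Big(\log\|B_i\|+\log\frac{\alpha_{i-1}}2\Big)\ge\lambda n_k-o(n_k).
\]
The same bound holds for $G_{0,n_k}$, because $G_{0,n_{k_0}}$ is invertible. For
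$n_{k-1}<n\le n_k$, \eqref{upper} gives
$\|G_{0,n}\|\ge\|G_{0,n_k}\|/\|G_{n,n_k}\|\ge e^{\lambda n-o(n)}$. The opposite
bound is contained in \eqref{upper}.

\smallskip
(iii) The map $g^\top$ satisfies Hypothesis~\ref{hypG} with the same $a$ and the
same $\lambda$, and $G_{m,n}^\top$ is a product of $n-m$ independent copies of it.
The proof of (i), with the constant vector $f$, therefore shows that almost
surely, for every predicted $E$ and small $\theta$,
\[
\log|G_{m,n}^\top f|\ge(n-m)\lambda-o(m),\qquad m\le n\le(1+\theta)m.
\]
Given $n$, take $m:=\lceil n/(1+\theta)\rceil$ and $w:=\widehat{G_{0,m}v}$. By the
assumption on $v$, we have $\log|G_{m,n}w|=(n-m)\lambda+o(n)$. In view of
\eqref{window} and \eqref{svd}, these two estimates give
$|x\cdot f|\ge e^{-o(n)}$ and $|y\cdot w|\ge e^{-o(n)}$. Hence
\[
|f\cdot G_{0,n}v|\ge\big(|x\cdot f|\,|y\cdot w|-\|R\|\big)\,
\|G_{m,n}\|\,|G_{0,m}v|\ge e^{\lambda n-o(n)}.
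\]
The opposite bound follows from $|f\cdot G_{0,n}v|\le|G_{0,n}v|$. \qed

\subsection{A counter-example}
The moment condition on $V_0$ in Theorem~\ref{thm-jacobi} cannot be weakened.

\begin{pro}
Let $W=1$ and $L_n=1$, and assume that $\E\log^+|V_0|=\infty$. Almost surely, for
every $E\in\R$, every $\psi\in\cK(E)$ satisfies
$\liminf_{n\to+\infty}n^{-1}\log|\psi(n)|=-\infty$.
\end{pro}

\begin{proof}
For every $K>0$, the series $\sum_n\P(\log|V_n|>Kn)$ diverges. By the second
Borel--Cantelli lemma, $\limsup_nn^{-1}\log|V_n|=+\infty$ almost surely. The
conclusion follows from
$|E-V_n|\,|\psi(n)|\le|\psi(n-1)|+|\psi(n+1)|\le e^{o(n)}$.
\end{proof}

\end{document}
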